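\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
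\newcommand{\sing}{\mathrm{sing}}
\newcommand{\reg}{\mathrm{reg}}

\title[Convolution algebras of semisimple Lie groups]{Convolution algebras of semisimple Lie groups:\\ deformations and the classical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Hochschild cohomology of the smooth convolution algebra of a semisimple Lie group in all degrees. It is assembled from the symmetric powers of the adjoint representations of the centralizers of semisimple elements. This determines the simple groups whose convolution algebra is infinitesimally rigid. Carried out on the Lie algebra, the same argument computes the smooth Poisson cohomology of the dual of every real semisimple Lie algebra.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A Lie groupoid can be deformed, and so can its convolution algebra. The first problem is governed by the deformation cohomology of \cite{cms}, the second by Hochschild cohomology. Kosmeijer and Posthuma \cite{kp} linked the two by a cochain map, and proposed that the Hochschild cohomology should be computed from the symmetric powers of the adjoint representation. For proper \'etale groupoids the Hochschild cohomology is known \cite{nppt}. Much less is known when the isotropy groups are noncompact and of positive dimension, even for groupoids with a single object. A semisimple Lie group $G$ is the natural test case. Its deformation cohomology vanishes, so any deformation of $\A_G=C_c^\infty(G)$ must have a different origin.

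In this article we carry out the computation for all connected semisimple groups with finite centre. Let $\fl\subset\g$ run over the finitely many conjugacy classes of centralizers of semisimple elements of $G$. We show in Theorem~\ref{hochschild} that $HH^k(\A_G)$ has a finite filtration with
\[
\gr HH^k(\A_G)\cong\bigoplus_{\fl}\ \bigoplus_{p\geq0}H^{k-c(\fl)}\big(N_G(\fl),\ \mathcal T_\fl\otimes\Sym^p[\fl,\fl]\otimes o_\fl\big).
\]
Here $c(\fl)$ is the codimension of the symmetric space of $\fl$ in that of $\g$, $o_\fl$ is its orientation character, and $\mathcal T_\fl$ is a space of distributions on the elements with centralizer $\fl$. The term $\fl=\g$ contains the classes proposed in \cite{kp}. The other terms are twisted sectors, and they vanish below the real rank when $G$ is simple. It follows that for simple $G$ the algebra $\A_G$ has no nontrivial infinitesimal or formal deformations, except in three cases: the Hermitian groups, the groups locally isomorphic to $SO(n,1)$, and the double cover of $SL(3,\R)$ (Theorem~\ref{rigidity}).

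The classical limit of $\A_G$ is the Poisson manifold $\g^*$, whose smooth Poisson cohomology is the subject of an older problem. It was computed for compact $\g$ by Ginzburg and Weinstein \cite{gw}, and for $\mathfrak{sl}(2,\R)$ and $\mathfrak{sl}(2,\C)$ by M\u{a}rcu\c{t} and Zeiser \cite{mz1,mz2}. We know of no computation for other noncompact simple algebras. Our proof gives the answer for every semisimple $\g$ (Theorem~\ref{poisson}). For simple $\g$, the second Poisson cohomology vanishes exactly when $\g$ is compact or $\g=\mathfrak{so}(2k+1,1)$. We also obtain non-linearizable Poisson structures for $\mathfrak{so}(2k,1)$, $\mathfrak{sp}(k,1)$ and $\mathfrak f_{4(-20)}$.

Earlier work on $\A_G$ concerns Hochschild and cyclic \emph{homology}; see \cite{bb,nistor} and the recent \cite{hp}. As in \cite{bb}, we start by passing to the conjugation action. For cohomology the coefficients are compactly supported distributions, and the difficulty is to control supports and growth where conjugacy classes degenerate. The idea of separating formal from flat functions, and of retracting orbits onto their points of minimal norm, comes from \cite{mz1,mz2}. We replace the global retraction used there by one for each centralizer, combining Harish-Chandra's descent \cite{hc} with the convexity argument of Kempf and Ness \cite{kn}. Nilpotent orbits are then removed by a holonomicity argument in the style of Hotta and Kashiwara \cite{hk}. We do not treat general Lie groupoids.

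Section~\ref{prelim} fixes notation and reduces Hochschild cohomology to group cohomology. Section~\ref{descent} contains the main argument, which computes the differentiable cohomology of the action groupoids $G\ltimes G$ and $G\ltimes\g$. Section~\ref{deformations} applies it to the convolution algebra, and Section~\ref{classical} to the classical limit.

\section{Preliminaries}\label{prelim}

Throughout, $G$ is a connected semisimple Lie group with finite centre. We fix a Cartan involution $\theta$, with decomposition $\g=\fk\oplus\fp$ and maximal compact subgroup $K$, and give $\g$ the associated inner product. We put $n=\dim\g$ and $d=\dim\fp$. Functions and cochains are complex valued. A function is \emph{flat} along a closed set if it vanishes there with all its derivatives.

\subsection{Centralizers}
Let $Y$ be either $G$ or $\g$, with the adjoint action $g\cdot y$. Put
\[
a(y)=\Ad(y)-1\quad(Y=G),\qquad a(y)=\ad(y)\quad(Y=\g).
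\]
Let $\|y\|$ be the Hilbert--Schmidt norm of $a(y)$. This is a proper $K$-invariant function on $Y$.

By a \emph{centralizer} we mean a subalgebra $\fl=\ker a(y)^n$, that is, the centralizer of the semisimple part of some $y\in Y$. It is reductive and contains a Cartan subalgebra. After conjugation this Cartan subalgebra is $\theta$-stable, and then so is $\fl$. There are finitely many conjugacy classes of centralizers, and we fix a set $\mathcal L(Y)$ of such representatives. For $\fl\in\mathcal L(Y)$ we write
\[
\fl=\fz\oplus\fs=\fk_\fl\oplus\fp_\fl,\qquad \fq=\fp\cap\fl^\perp,\qquad c(\fl)=\dim\fq,
\]
where $\fz$ is the centre and $\fs=[\fl,\fl]$. Let $N=N_G(\fl)$ and let $L$ be its identity component. Put $K_N=K\cap N$ and $K_L=K\cap L$. The group $W=N/L=K_N/K_L$ is finite. By Mostow's theorem \cite{mostow}, the map
\begin{equation}\label{mostow}
N\times_{K_N}(\fq\times K)\to G,\qquad [x,Z,k]\mapsto x\exp(Z)k
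\end{equation}
is a diffeomorphism.

Put $T=Z_G(\fl)$ if $Y=G$, and $T=\fz$ if $Y=\g$. The group $L$ acts trivially on $T$. For $t\in T$ the operator $a(t)$ is diagonal in the root decomposition, and is therefore normal. Let $T_\sing$ be the set where $a(t)$ is not invertible on $\fl^\perp$, and let $T_\reg$ be its complement. We use three $W$-modules:
\begin{align*}
\mathcal F_\fl&=\{f\in C^\infty(T):f\text{ is flat along }T_\sing\},\\
\mathcal T_\fl&=\mathcal F_\fl'=\E'(T)/\{\text{distributions supported in }T_\sing\},\\
\mathcal C_\fl&=\prod_{p\geq0}\mathcal F_\fl\otimes(\Sym^p\fs^*)^\fs .
\end{align*}
Finally, $o_\fl$ denotes the character of $W$ on $\det\fp_\fl$. It is also the character on $\det\fq$, because $K$ is connected.

\subsection{Invariant forms}
We treat group cohomology and Lie algebra cohomology together. Let $\fk'$ be either $0$ or $\fk$, and put $P=G/K$ or $P=G$ accordingly. For a smooth $G$-module $M$, let $C^\bullet(M)$ be the complex of $M$-valued forms on $P$ which are invariant under $G$ and, if $P=G$, also under right translation by $K$. Thus
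\[
C^\bullet(M)=C^\bullet(\g\oplus\fk',K;M),
\]
with $K$ embedded diagonally. Its cohomology $H^\bullet(M)$ is $H^\bullet(\g,K;M)=H^\bullet(G,M)$ if $\fk'=0$, by van Est's theorem. It is $H^\bullet(\g,M)$ if $\fk'=\fk$, by averaging over $K$. See \cite{bw} for these facts.

Let $P_\fl\subset P$ be the image of $NK$. For a smooth $N$-module $M$, the invariant forms on $P_\fl$ make up the complex
\[
C^\bullet_\fl(M)=C^\bullet(\fl\oplus\fk',K_L;M)^W,
\]
with cohomology $H^\bullet_\fl(M)$. Both $C^\bullet$ and $C^\bullet_\fl$ are exact functors.

\begin{lem}\label{acyclic}
If $M$ is a smooth Fr\'echet $L$-module with $H^\bullet(\fs,M)=0$, then $C^\bullet(\fl\oplus\fk',K_L;M)$ is acyclic.
\end{lem}
\begin{proof}
Since $\fs$ is an ideal in $\mathfrak u=\fl\oplus\fk'$, we have $H^\bullet(\mathfrak u,M)=0$. The Hochschild--Serre spectral sequence of $\fk_\fl\subset\mathfrak u$ has $E_2=H^\bullet(\mathfrak u,K_L;M)\otimes H^\bullet(\fk_\fl)$, as $K_L$ is compact and connected. The lowest nonzero group $H^p(\mathfrak u,K_L;M)$ would survive to $E_\infty$.
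\end{proof}

We shall use two consequences of the closed range theorem. A complex of Fr\'echet spaces is exact if and only if its dual is exact. If its cohomology is Hausdorff, then the cohomology of the dual is the dual of the cohomology.

\subsection{The Hochschild complex of the convolution algebra}
Fix a Haar measure and let $\A=\A_G=C_c^\infty(G)$. In degree $k\geq1$, Hochschild cochains are bounded $k$-linear maps $\A^k\to\A$. In degree $0$ we take $\E'(G)$, as suggested in \cite{kp}. This choice affects only $HH^0$ and $HH^1$.

\begin{prop}\label{reduction}
$HH^\bullet(\A_G)\cong H^\bullet(\g,K;\E'(G))$, where $G$ acts by conjugation.
\end{prop}
\begin{proof}
We work with bornological bimodules and linearly split exact sequences \cite{meyer}. Multiplication $\A\hat\otimes\A=C_c^\infty(G\times G)\to\A$ has the sections $f\mapsto f(gh)\varphi(h)$ and $f\mapsto f(gh)\varphi(g)$, where $\int\varphi=1$. So $\A$ is projective as a left and as a right module over its unitalization $\A^+$.

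A bounded one-sided module map $\A\to\A$ is convolution with some $u\in\E'(G)$. Likewise, a bounded bimodule map $\A\hat\otimes\A\to\A$ has the form $f\otimes f'\mapsto f*u*f'$ with $u\in\E'(G)$. Indeed, such maps commute with translations, so evaluation at the unit produces a distribution $u$. Its support is compact, because functions supported in a fixed compact set are sent to functions supported in a fixed compact set.

The bimodule $\C=\A^+/\A$ has the projective resolution $(\A\to\A^+)\hat\otimes(\A\to\A^+)$. Hence $\Ext^\bullet(\C,\A)$ is the cohomology of $\A\to\E'(G)^{\oplus2}\to\E'(G)$. This is $\E'(G)/\A$, placed in degree one. The usual Hochschild complex computes $\Ext^\bullet(\A^+,\A)$, and the map $\Ext^1(\C,\A)\to\Ext^1(\A^+,\A)$ sends $u$ to the derivation $[-,u]$. With our choice in degree $0$, the long exact sequence therefore gives $HH^\bullet(\A)\cong\Ext^\bullet(\A,\A)$.

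Multiplication in $G$ defines a trivial bundle $(G\times G)/K\to G$ with fibre $G/K\cong\R^d$. The compactly supported de Rham complex along its fibres is a split resolution of $\A$ by the projective bimodules $(\A\hat\otimes\A\otimes\Lambda^k\fp)_K$. Applying $\operatorname{Hom}(-,\A)$ gives $C^\bullet(\g,K;\E'(G))$.
\end{proof}

\section{From the group to its centralizers}\label{descent}

\subsection{The filtration}
Let $Y_m=\{y\in Y:\dim\ker a(y)^n\geq m\}$. This closed invariant set is cut out by coefficients of the characteristic polynomial of $a(y)$. Let $I_m\subset C^\infty(Y)$ be the ideal of functions flat along $Y_m$. Then
\[
0=I_0\subset I_1\subset\dots\subset I_{n+1}=C^\infty(Y).
\]
For $\fl\in\mathcal L(Y)$ define the $N$-equivariant map
\[
j:T\times\fs\to Y,\qquad j(t,v)=t\exp v\ \ (Y=G),\qquad j(t,v)=t+v\ \ (Y=\g).
\]
If $\dim\fl=m$, then $T_\sing\subset Y_{m+1}$. So for $f\in I_{m+1}$, the Taylor series of $j^*f$ along $T\times0$ lies in
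\[
V_\fl=\prod_{p\geq0}\mathcal F_\fl\otimes\Sym^p\fs^*.
\]
Together with restriction of forms to $P_\fl$, this defines a continuous cochain map $C^\bullet(I_{m+1})\to C^\bullet_\fl(V_\fl)$. By Whitehead's lemma and Lemma~\ref{acyclic}, the nontrivial $\fs$-isotypic parts of $\Sym^p\fs^*$ have no cohomology. Hence
\begin{equation}\label{local}
H^\bullet_\fl(V_\fl)=\big(H^\bullet(\fl\oplus\fk',\fk_\fl)\otimes\mathcal C_\fl\big)^W,
\end{equation}
and this space is Hausdorff. The goal of this section is the following result.

\begin{thm}\label{main}
For $Y=G$ or $\g$, for $\fk'=0$ or $\fk$, and for all $m$ and $k$, the sequence
\[
0\to H^k(I_m)\to H^k(I_{m+1})\to\bigoplus_{\substack{\fl\in\mathcal L(Y)\\ \dim\fl=m}}\big(H^k(\fl\oplus\fk',\fk_\fl)\otimes\mathcal C_\fl\big)^W\to0
\]
is exact, and its terms are Hausdorff.
\end{thm}

\subsection{Tubes}
Fix $\fl\in\mathcal L(Y)$ of dimension $m$. For $t\in T$, let $\delta(t)$ be the minimum of $1$ and the moduli of the eigenvalues of $a(t)$ on $\fl^\perp$. For $v\in\fs$, let $\rho(v)$ be the spectral radius of $\ad v$ on $\g$. Let $\mathcal N=\{\rho=0\}$ be the nilpotent cone of $\fs$, and put
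\[
U=\{(t,v)\in T\times\fs:\rho(v)<\delta(t)/10\}.
\]
Let $(t,v)\in U$ and $y=j(t,v)$. Since $a(t)$ commutes with $\ad v$, the eigenvalues $\lambda$ of $a(y)$ satisfy
\begin{equation}\label{gap}
|\lambda|<\delta(t)/5\ \text{ on }\fl,\qquad |\lambda|>\delta(t)/2\ \text{ on }\fl^\perp .
\end{equation}
Moreover, if $\delta(t)<1$, some eigenvalue on $\fl^\perp$ has $|\lambda|\leq2\delta(t)$.

\begin{lem}\label{tubes}
The map $G\times_NU\to Y$, $[g,t,v]\mapsto g\cdot j(t,v)$, is an open embedding. Call its image the \emph{tube} of $\fl$. The tubes of the $m$-dimensional members of $\mathcal L(Y)$ are disjoint, miss $Y_{m+1}$, and cover $Y_m\setminus Y_{m+1}$. A point $g\cdot j(t,v)$ of a tube lies in $Y_m$ if and only if $v\in\mathcal N$.
\end{lem}
\begin{proof}
The map is a local diffeomorphism, because $a(j(t,v))$ is invertible on $\fl^\perp$ and $\exp$ is regular at $v$. By \eqref{gap}, the point $y=g\cdot j(t,v)$ determines $\Ad(g)\fl$, as the sum of the generalized eigenspaces of the $m$ smallest eigenvalues of $a(y)$. The point $j(t,v)$ determines $v$: for $Y=G$, the operator $\ad v|_\fl$ is the principal logarithm of $\Ad j(t,v)|_\fl$. This proves injectivity and disjointness. The remaining claims follow from \eqref{gap} and the Jordan decomposition.
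\end{proof}

We need an invariant cutoff function. Let $c_i(v)$ be the coefficient of degree $i$ in $v$ of the characteristic polynomial of $\ad v$ on $\g$. With $e=2\cdot n!$, put
\[
q(v)=\sum_{i=1}^nc_i(v)^{e/i},\qquad w(t)=\left(\frac{\det a(t)|_{\fl^\perp}}{40\,(1+\|t\|^2)^{n/2}}\right)^{e}.
\]
Both functions are smooth and $N$-invariant. We have $\rho\leq2q^{1/e}$ and $w\leq(\delta/40)^e$, and on compact sets $w$ is bounded below by a multiple of $\delta^{ne}$. Hence
\[
\Sigma=\{(t,v)\in T_\reg\times\fs:q(v)\leq w(t)\}
\]
is contained in $U$. Choose $\psi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and put $\chi=\psi(q/w)$. This function is supported in $\Sigma$ and equals $1$ near $T_\reg\times\mathcal N$. We also regard it as a $G$-invariant function on the tube.

By \eqref{mostow}, the tube has the coordinates
\[
\Theta:K\times_{K_N}(U\times\fq)\to Y,\quad \Theta[k,t,v,Z]=k\cdot\Psi(t,v,Z),\quad \Psi(t,v,Z)=\exp(-Z)\cdot j(t,v).
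\]
For $R>0$ let $\Sigma_R=\{(t,v,Z)\in\Sigma\times\fq:\|\Psi(t,v,Z)\|\leq R\}$. Call a smooth map \emph{tempered} if, on each $\Sigma_R$, it and each of its derivatives is $O(\delta^{-\nu})$ for some $\nu$. Call it \emph{negligible} if they are $O(\delta^\nu)$ for every $\nu$. When $k\in K$ is present, the bounds are to be uniform in $k$.

\begin{lem}\label{estimates}
\leavevmode
\begin{itemize}
\item[\textbf{a)}] If $(t,v,Z)\in\Sigma_R$, then $(t,v,sZ)\in\Sigma_R$ for $0\leq s\leq1$, and $(t,v)$ lies in a compact subset of $T\times\fs$ depending only on $R$.
\item[\textbf{b)}] On $\Sigma_R$ we have $e^{|Z|}=O(\delta^{-\nu})$ for some $\nu$.
\item[\textbf{c)}] The cutoff $\chi$ is tempered. So are the differential of \eqref{mostow} at $[1,Z,1]$ and its inverse.
\item[\textbf{d)}] If $f\in I_{m+1}$, then $f\circ\Theta$ is negligible. Conversely, let $f$ be a smooth function on the tube, supported in $G\cdot j(\Sigma)$, such that $f\circ\Theta$ is negligible. Then its extension by zero lies in $I_{m+1}$.
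\end{itemize}
\end{lem}
\begin{proof}
\textbf{a)} Put $A=a(j(t,v))$. Since $\ad Z$ is symmetric, the function
\[
s\mapsto\|\Psi(t,v,sZ)\|^2=\|e^{-s\ad Z}Ae^{s\ad Z}\|^2
\]
is a sum of exponentials with nonnegative coefficients, so it is convex. Its derivative at $0$ is $-2\tr(\ad Z\,[A,A^*])$. The normal operator $a(t)$ commutes with $A$, hence also with $A^*$. Write $Z=a(t)Z'$ with $Z'\in\fl^\perp$. Then $\ad Z$ equals $\Ad(t)\ad(Z')\Ad(t)^{-1}-\ad Z'$ or $[\ad t,\ad Z']$, so the trace vanishes. The function is therefore nondecreasing for $s\geq0$.

In particular $\|j(t,v)\|\leq R$. For $Y=\g$ this bounds $t$ and $v$. For $Y=G$, the operator $\ad v|_\fl$ is the logarithm of a bounded operator with spectrum in $|z-1|<1/5$. So $v$ is bounded, and then so is $t$.

\textbf{b)} Let $\Pi$ be the orthogonal projection onto $\fl$. By \eqref{gap}, $e^{-\ad Z}\Pi e^{\ad Z}$ is the spectral projection of $a(\Psi)$ for the disc $|z|<\delta/3$. By Cauchy's formula and Cramer's rule, it is $O(\delta^{-n})$ on $\Sigma_R$.

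On the other hand, for a unit vector $Z\in\fq$ the function $s\mapsto\log\|e^{-s\ad Z}\Pi e^{s\ad Z}\|$ is convex, with derivative zero at $0$. It is strictly increasing for $s\geq0$, because $Z$ does not normalize $\fl$. By compactness of the unit sphere and by convexity, it is at least $\epsilon s$ for $s\geq1$, with $\epsilon>0$ independent of $Z$. Comparing the two bounds gives the claim.

\textbf{c)} The claim for $\chi$ follows from a) and the lower bound on $w$. The differential of \eqref{mostow} is
\[
\fp_\fl\oplus\fq\oplus\fk\to\g,\qquad(\xi,Z',\kappa)\mapsto e^{-\ad Z}\xi+\frac{1-e^{-\ad Z}}{\ad Z}Z'+\kappa .
\]
It is tempered by b). Its $\fp$-component is $u=\cosh(\ad Z)\xi+\frac{\sinh\ad Z}{\ad Z}Z'$. Apply the contraction $\ad Z/\sinh\ad Z$ and pair with $\xi$. Since $x\coth x\geq1$ and $\xi\perp Z'$, we get $|\xi|\leq|u|$. This bounds $Z'$ and $\kappa$ in turn, so the inverse is $O(e^{\nu|Z|})$. Its derivatives are polynomials in the inverse and in the derivatives of the differential, so it is tempered.

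\textbf{d)} By a) and b), $\Theta$ is tempered. Its differential is composed of three maps: the differential in c), the differential of $G\times_NU\to Y$ at $[1,t,v]$, and the action of $k\exp(-Z)$. The second has an inverse of size $O(\delta^{-n})$, by a) and \eqref{gap}. Hence $(d\Theta)^{-1}$ is tempered, and all derivatives of $\Theta^{-1}$ are bounded by powers of $1/\delta$.

Let $\mu(y)$ be the minimum of $1$ and the $(m+1)$-st smallest modulus of an eigenvalue of $a(y)$. On the tube, $\mu$ is comparable to $\delta$. The function $\mu$ is continuous and subanalytic, with zero set $Y_{m+1}$. By \L ojasiewicz's inequality, on compact sets each of $\mu$ and $\min(1,\operatorname{dist}(-,Y_{m+1}))$ is bounded below by a multiple of a power of the other. So $f\circ\Theta$ is negligible if and only if, on bounded parts of $G\cdot j(\Sigma)$, every derivative of $f$ decays faster than every power of the distance to $Y_{m+1}$. Finally, a) and b) show that $G\cdot j(\Sigma)$ is closed in $Y\setminus Y_{m+1}$. Both assertions follow.
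\end{proof}

\subsection{Descent to the centralizers}
Let $F$ be the space of smooth functions on $T\times\fs$ which are flat along $T_\sing\times\fs$. Let $F_0\subset F_1\subset F$ be the subspaces of functions which are also flat along $T\times\mathcal N$ and along $T\times0$, respectively. By Borel's lemma $F/F_1=V_\fl$. By \L ojasiewicz's inequality, $F$ consists of the smooth functions on $T_\reg\times\fs$ all of whose derivatives are $O(\delta^\nu)$ on bounded sets, for every $\nu$.

An element of $C^\bullet(I_{m+1})$ is an equivariant family of forms $\eta_y$ on $P$. Over the tube it is determined by the $N$-equivariant family $\eta_{j(t,v)}$. In terms of \eqref{mostow}, define $\phi:[0,1]\times P\to P$ by $\phi_s[x,Z,k]=[x,sZ,k]$. It commutes with the left action of $N$ and, for $P=G$, with the right action of $K$. The map $\phi_0$ is a retraction onto $P_\fl$. We put
\begin{align*}
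(\mathsf r\eta)_{t,v}&=\chi(t,v)\,\eta_{j(t,v)}|_{P_\fl},\\
(\mathsf e\zeta)_{j(t,v)}&=\chi(t,v)\,\phi_0^*\zeta_{t,v},\\
(\mathsf h\eta)_{j(t,v)}&=\chi(t,v)^2\int_0^1\iota_{\partial_s}\phi^*\eta_{j(t,v)}\,ds .
\end{align*}
The last two are extended equivariantly over the tube, and by zero outside it.

\begin{prop}\label{equivalence}
These formulas define cochain maps $\mathsf r:C^\bullet(I_{m+1})\to C^\bullet_\fl(F)$ and $\mathsf e:C^\bullet_\fl(F)\to C^\bullet(I_{m+1})$, and an operator $\mathsf h$ on $C^\bullet(I_{m+1})$. Summed over all $\fl$ of dimension $m$, they induce a homotopy equivalence
\[
C^\bullet(I_{m+1}/I_m)\simeq\bigoplus_{\dim\fl=m}C^\bullet_\fl(F/F_0).
\]
\end{prop}
\begin{proof}
Let $\tilde\eta(t,v,Z)\in\Lambda(\fp_\fl\oplus\fq\oplus\fk')^*$ be the value of $\eta_{j(t,v)}$ at the point $\exp Z$, in the coordinates \eqref{mostow}. By equivariance, it is the pullback, under the differential of \eqref{mostow}, of the value of $\eta_{\Psi(t,v,Z)}$ at the base point. By Lemma~\ref{estimates} c) and d), $\tilde\eta$ is negligible when $\eta\in C^\bullet(I_{m+1})$. Conversely, a family supported in $G\cdot j(\Sigma)$ with $\tilde\eta$ negligible belongs to $C^\bullet(I_{m+1})$.

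In these coordinates, and up to the tempered factors $\chi$ and $\chi^2$, the three operators are simple. The map $\mathsf r$ sets $Z=0$. The map $\mathsf e$ produces a function independent of $Z$. The map $\mathsf h$ is an integral of $\iota_Z\tilde\eta(t,v,sZ)$ against powers of $s$. By Lemma~\ref{estimates} a) and b), all three preserve negligibility, so they are well defined.

The function $\chi$ does not depend on the point of $P$, so it commutes with the differential. Cartan's homotopy formula gives
\[
\mathsf r\mathsf e=\chi^2,\qquad d\mathsf h+\mathsf hd=\chi^2-\mathsf e\mathsf r .
\]
The three operators preserve flatness along $\{v\in\mathcal N\}$, which by Lemma~\ref{tubes} is the trace of $Y_m$ on the tube. So they pass to the quotients. Multiplication by $1-\chi^2$ maps $F$ into $F_0$. The tubes are disjoint, and multiplication by $1-\sum_\fl\chi^2$ maps $I_{m+1}$ into $I_m$. This proves the last assertion.
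\end{proof}

\subsection{Nilpotent orbits do not contribute}
Let $D$ be the algebra of differential operators on $\fs$ with complex polynomial coefficients, and let $E\in D$ be the Euler vector field. Let $p_1,\dots,p_r$ be real homogeneous generators of the invariant polynomials on $\fs$. The adjoint action defines a Lie algebra map $\fs\to D$.

\begin{lem}\label{holonomic}
Let $M$ be a $D$-module on which each $p_i$ is locally nilpotent and $E-\lambda$ is bijective for all $\lambda\in\C$. Then $H^\bullet(\fs,M)=0$.
\end{lem}
\begin{proof}
Put $\mathfrak b=\fs_\C\oplus\C p_1\oplus\dots\oplus\C p_r$, a Lie algebra mapping to $D$. Let $\mathcal M=D\otimes\Lambda^\bullet\mathfrak b$ be the Chevalley--Eilenberg complex of free left $D$-modules, so that $\operatorname{Hom}_D(\mathcal M,M)=C^\bullet(\mathfrak b,M)$.

Filter $\mathcal M$ by order. The associated graded complex is the Koszul complex of the symbols of $\mathfrak b$. These symbols vanish exactly on the union of the conormal bundles of the complex nilpotent orbits. There are finitely many such orbits, so the cohomology modules of $\mathcal M$ are holonomic. In particular their endomorphism algebras are finite-dimensional \cite{bjork}.

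The field $E$ commutes with $\fs$ and rescales each $p_i$. Therefore
\[
\tilde E(Q\otimes x)=-QE\otimes x+Q\otimes[E,x]
\]
is an endomorphism of the complex $\mathcal M$. Some nonzero polynomial in $\tilde E$ kills the cohomology of $\mathcal M$. As $\mathcal M$ is a bounded complex of free modules, a power $b(\tilde E)$ of this polynomial is null-homotopic.

On $C^\bullet(\mathfrak b,M)=\Lambda^\bullet\mathfrak b^*\otimes M$, the operator $\tilde E$ acts as $-E$ plus a diagonal operator on $\Lambda^\bullet\mathfrak b^*$. So $b(\tilde E)$ is bijective there, and $H^\bullet(\mathfrak b,M)=0$. This says that $p_r$ is bijective on the cohomology of $\fs_\C\oplus\C p_1\oplus\dots\oplus\C p_{r-1}$. It is also locally nilpotent, so that cohomology vanishes. Repeating this $r$ times gives the result.
\end{proof}

\begin{prop}\label{nilpotent}
The Taylor expansion $F/F_0\to V_\fl$ induces an isomorphism on $H^\bullet_\fl$.
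\end{prop}
\begin{proof}
The kernel is $F_1/F_0$. By Lemma~\ref{acyclic} it suffices to show that $H^\bullet(\fs,F_1/F_0)=0$. Since $\fs$ is unimodular, the dual of $C^\bullet(\fs,F_1/F_0)$ is, up to a shift, $C^\bullet(\fs,M)$ with $M=(F_1/F_0)'$. The algebra $D$ acts on $F_1$ and $F_0$, and on $M$ by formal adjoints. We check the hypotheses of Lemma~\ref{holonomic}.

On $F_1$ the operator $E-\lambda$ has the continuous inverse
\[
f\mapsto\int_0^1s^{-\lambda-1}f(t,sv)\,ds .
\]
The integral converges by flatness at $v=0$. It preserves $F_0$ because $\mathcal N$ is a cone. So $E-\lambda$ is bijective on $F_1/F_0$, and hence on $M$, for every $\lambda$.

A functional $u\in M$ is bounded by the $C^\nu$-norm on some compact set. For $f\in F_1$, the function $(1-\psi(p_i/\epsilon))p_i^{\nu+1}f$ lies in $F_0$, and it tends to $p_i^{\nu+1}f$ in that norm as $\epsilon\to0$. Hence $p_i^{\nu+1}u=0$.
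\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{equivalence} and~\ref{nilpotent} identify $H^\bullet(I_{m+1}/I_m)$ with $\bigoplus_\fl H^\bullet_\fl(V_\fl)$, which is given by \eqref{local}. For exactness it remains to show that $H^\bullet(I_{m+1})$ maps onto this sum.

We have $\mathcal C_\fl=\mathcal F_\fl[[p_1,\dots,p_r]]$. By Borel's lemma with values in the Fr\'echet space $\mathcal F_\fl$, every element of $\mathcal C_\fl$ is the Taylor series of an $L$-invariant function $f(t,p_1(v),\dots,p_r(v))\in F$. Multiply such functions by cocycles of $C^\bullet(\fl\oplus\fk',K_L;\C)$ and average over $W$. This lifts every class in \eqref{local} to a cocycle $\zeta\in C^\bullet_\fl(F)$. The cocycle $\mathsf e\zeta\in C^\bullet(I_{m+1})$ maps to the given class, and to zero in the other summands.

We prove the Hausdorff property by induction on $m$, writing $Z^k$ and $B^k$ for cocycles and coboundaries. Let $Z_0\subset Z^k(I_{m+1})$ consist of the cocycles with zero image in $\bigoplus H^k_\fl(V_\fl)$. It is closed, because that sum is Hausdorff. The map
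\[
Z^k(I_m)\oplus C^{k-1}(I_{m+1})\to Z_0,\qquad(\zeta,\beta)\mapsto\zeta+d\beta
\]
is onto, hence open. By exactness, the preimage of $B^k(I_{m+1})$ is $B^k(I_m)\oplus C^{k-1}(I_{m+1})$, which is closed by induction. So $B^k(I_{m+1})$ is closed.
\end{proof}

\section{Deformations of the convolution algebra}\label{deformations}

\subsection{The Hochschild cohomology}
In this section $Y=G$ and $\fk'=0$.

\begin{thm}\label{hochschild}
The space $HH^k(\A_G)$ has a finite filtration with
\begin{align*}
\gr HH^k(\A_G)&\cong\bigoplus_{\fl\in\mathcal L(G)}\Big(H^{k-c(\fl)}(\fl,\fk_\fl)\otimes o_\fl\otimes\mathcal T_\fl\otimes(\Sym\fs)^\fs\Big)^W\\
&\cong\bigoplus_{\fl\in\mathcal L(G)}\ \bigoplus_{p\geq0}H^{k-c(\fl)}\big(N,\ \mathcal T_\fl\otimes\Sym^p\fs\otimes o_\fl\big).
\end{align*}
The term $\fl=\g$ is a subspace of $HH^k(\A_G)$. It equals $\C[Z(G)]\otimes\bigoplus_pH^k(G,\Sym^p\g)$, and is induced by the distributions supported on the centre.
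\end{thm}
\begin{proof}
A volume form on $\fp$ identifies $C^k(\g,K;\E'(G))$ with the dual of $C^{d-k}(\g,K;C^\infty(G))$, compatibly with the differentials up to sign. By Proposition~\ref{reduction} and the Hausdorff property in Theorem~\ref{main},
\[
HH^k(\A_G)\cong H^{d-k}(C^\infty(G))'.
\]
Now dualize the exact sequences of Theorem~\ref{main}, which consist of Fr\'echet spaces. The dual of $\mathcal C_\fl$ is $\mathcal T_\fl\otimes(\Sym\fs)^\fs$. The dual of $H^{d-k}(\fl,\fk_\fl)=(\Lambda^{d-k}\fp_\fl^*)^{K_L}$ is $H^{k-c(\fl)}(\fl,\fk_\fl)\otimes o_\fl$. This gives the first formula. The second follows from van Est's theorem and Whitehead's lemma. The term $\fl=\g$ is dual to the last quotient, which is given by Taylor expansion along $T=Z(G)$.
\end{proof}

\subsection{Rigidity}
Suppose that $G$ is simple and noncompact. Then $\fp$ generates $\g$. So for $\fl\neq\g$, the number $c(\fl)$ is the codimension of a proper totally geodesic submanifold of $G/K$. We use two results on such submanifolds.
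\begin{itemize}
\item The codimension is at least the real rank of $G$ (Berndt and Olmos \cite{bo}).
\item Codimension one or two occurs only if $\g$ is $\mathfrak{so}(k,1)$, $\mathfrak{su}(k,1)$, $\mathfrak{so}(k,2)$ or $\mathfrak{sl}(3,\R)$ (Onishchik \cite{onishchik}; see also \cite{bo}).
\end{itemize}
The first shows that the proposal of \cite{kp} gives the whole answer in a stable range, up to translation by the centre.

\begin{cor}
If $G$ is simple and $k$ is less than its real rank, then
\[
HH^k(\A_G)\cong\C[Z(G)]\otimes\bigoplus_{p\geq0}H^k(G,\Sym^p\g)\cong\C[Z(G)]\otimes(\Sym\g)^\g\otimes H^k(\g,\fk).
\]
\end{cor}

\begin{thm}\label{rigidity}
Let $G$ be a connected simple Lie group with finite centre. Then $HH^2(\A_G)\neq0$ if and only if one of the following holds:
\begin{itemize}
\item[\textbf{a)}] $G/K$ is a Hermitian symmetric space of positive dimension;
\item[\textbf{b)}] $\g=\mathfrak{so}(k,1)$ with $k\geq3$;
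\item[\textbf{c)}] $G$ is the double cover of $SL(3,\R)$.
\end{itemize}
In all other cases, every formal deformation of $\A_G$ by bounded cochains is trivial.
\end{thm}
\begin{proof}
If $G$ is compact, then $d=0$ and $HH^2=0$. Let $G$ be noncompact. The term $\fl=\g$ of Theorem~\ref{hochschild} is nonzero in degree two exactly when $H^2(\g,\fk)\neq0$, which is case a). Suppose that $G/K$ is not Hermitian. By Onishchik's theorem, the other terms vanish in degree two unless $\g=\mathfrak{so}(k,1)$ with $k\geq3$, or $\g=\mathfrak{sl}(3,\R)$.

In the first case, let $t\in G$ act on hyperbolic space as a rotation about a subspace of codimension two, through an angle outside $\pi\mathbb Z$. Its centralizer is $\fl=\mathfrak{so}(2)\oplus\mathfrak{so}(k-2,1)$, and $c(\fl)=2$. An element of $K_N$ that fixes $t$ commutes with the rotation of the plane $\fq$, so it preserves the orientation of $\fq$. Hence the $W$-average of the Dirac measure at $t$ is a nonzero element of $(o_\fl\otimes\mathcal T_\fl)^W$.

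For $\g=\mathfrak{sl}(3,\R)$, the two classes of Cartan subalgebras have $c=3$ and $c=4$. The only other proper centralizer is $\fl=\mathfrak{gl}(2,\R)$, with $c(\fl)=2$. Here $W$ has order two and is generated by $\operatorname{diag}(1,-1,-1)$. This element acts by $-1$ on $o_\fl$. It acts trivially on $(\Sym\fs)^\fs$, which is the polynomial ring on the Casimir element. So $HH^2\neq0$ exactly when $W$ acts nontrivially on $\mathcal T_\fl$.

In $SL(3,\R)$ the group $T$ is diagonal, and $W$ acts trivially on it. In the double cover, the lifts of $\operatorname{diag}(1,-1,-1)$ and $\operatorname{diag}(-1,-1,1)$ anticommute in $\mathrm{Spin}(3)$. The lifts of the second element lie in $T_\reg$, so $W$ acts nontrivially. These are the only two connected groups with this Lie algebra.

The last statement is the usual consequence of $HH^2=0$.
\end{proof}

In cases b) and c) we have produced infinitesimal deformations only. We do not claim that they integrate.

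\begin{ex}
Let $G=SL(2,\R)$, so that $d=2$. The centre contributes $\C[Z(G)]\otimes(\Sym\g)^\g$ in degrees $0$ and $2$. The diagonal subgroup has $c=1$. The part of its space $\mathcal T_\fl$ that is odd under inversion contributes in degree $1$, and the even part in degree $2$. The subgroup $SO(2)$ contributes all of its space $\mathcal T_\fl$ in degree $2$.
\end{ex}

\section{The classical limit}\label{classical}

\subsection{Poisson cohomology}
We now take $Y=\g\cong\g^*$ and $\fk'=\fk$. The Poisson cohomology of the linear Poisson structure $\pi$ on $\g^*$ is $H^\bullet_\pi(\g^*)=H^\bullet(\g,C^\infty(\g^*))$. Theorem~\ref{main} therefore reads as follows.

\begin{thm}\label{poisson}
Let $\g$ be a real semisimple Lie algebra. The smooth Poisson cohomology of $\g^*$ is Hausdorff, and it has a finite filtration with
\[
\gr H^k_\pi(\g^*)\cong\bigoplus_{\fl\in\mathcal L(\g)}\big(H^k(\fl\oplus\fk,\fk_\fl)\otimes\mathcal C_\fl\big)^W .
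\]
Here $\mathcal C_\fl$ is the ring of invariant formal power series on $[\fl,\fl]$, with coefficients in the smooth functions on the centre of $\fl$ that are flat along its singular set.
\end{thm}

The term $\fl=\g$ is the formal Poisson cohomology. The finite-dimensional factors are easy to describe. There is a spectral sequence
\begin{equation}\label{leray}
H^\bullet(\fl,\fk_\fl)\otimes H^\bullet(\fk)\Longrightarrow H^\bullet(\fl\oplus\fk,\fk_\fl),
\end{equation}
coming from the principal $K$-bundle $NK\to NK/K$. For a Cartan subalgebra $\fl=\fk_\fl\oplus\fa$, the abutment is $\Lambda^\bullet\fa^*\otimes H^\bullet(\fk)$.

\begin{ex}
For $\mathfrak{sl}(2,\R)$ we find formal classes in degrees $0$ and $3$. We find flat classes in degrees $0,1$ on the elliptic set, and in degrees $0,1,1,2$ on the hyperbolic set. For $\mathfrak{sl}(2,\C)$ we find formal classes in degrees $0,3,3,6$ and flat classes in degrees $0,1,3,4$. These are the cases treated in \cite{mz1,mz2}.
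\end{ex}

\begin{cor}\label{htwo}
For simple $\g$, we have $H^2_\pi(\g^*)=0$ if and only if $\g$ is compact or $\g=\mathfrak{so}(2k+1,1)$ with $k\geq1$.
\end{cor}
\begin{proof}
The term of $\fl$ is nonzero as soon as the stabilizer in $W$ of some $t\in T_\reg$ fixes a nonzero class in $H^2(\fl\oplus\fk,\fk_\fl)$. Indeed, we can multiply this class by a bump function at $t$ and average.

Let $\fl=\fk_\fl\oplus\fa$ be a maximally split Cartan subalgebra. The stabilizer of a regular element centralizes $\fl$, so it acts trivially on $\Lambda^\bullet\fa^*\otimes H^\bullet(\fk)$. This space is nonzero in degree two if $\dim\fa\geq2$, and also if $\dim\fa=1$ and $\fk$ has a nonzero centre.

In all remaining cases $\fk$ is semisimple. Then $H^1(\fk)=H^2(\fk)=0$, and \eqref{leray} gives $H^2(\fl\oplus\fk,\fk_\fl)=H^2(\fl,\fk_\fl)$. This vanishes if $\g$ is compact.

Let $\g=\mathfrak{so}(2k+1,1)$. Every Cartan subalgebra is conjugate to the sum of $\fa$ and a maximal torus of $\mathfrak{so}(2k)$. So $\fp_\fl$ is the sum of $\fa$ and some planes, and $L/K_L$ is a line or a hyperbolic space of odd dimension. It carries no invariant two-form, so every term vanishes.

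There remain $\mathfrak{so}(2k,1)$ with $k\geq2$, $\mathfrak{sp}(k,1)$ and $\mathfrak f_{4(-20)}$. These have a Cartan subalgebra $\ft\subset\fk$ of dimension at least two. For a noncompact root $\beta$, the centralizer of a generic element of $\ker\beta$ is
\begin{equation}\label{wall}
\fl=\ker\beta\oplus\mathfrak{sl}(2,\R),\qquad \fk_\fl=\ft .
\end{equation}
Here $H^2(\fl,\fk_\fl)=\C$. The group $W$ acts freely on $T_\reg$, because centralizers in $G$ of elements of $\fk$ are connected.
\end{proof}

\subsection{Non-linearizable Poisson structures}
Conn \cite{conn} proved that a Poisson structure whose linear part at a zero is compact semisimple is smoothly linearizable. This fails in real rank at least two \cite{weinstein}, and in real rank one when $\fk$ has a nonzero centre \cite{weinstein,monnierzung}. It holds for $\mathfrak{so}(3,1)$, by the work of M\u{a}rcu\c{t} and Zeiser that begins with \cite{mz2}. As far as we know, the other simple algebras of real rank one have not been settled. The centralizers \eqref{wall} settle all of them except $\mathfrak{so}(2k+1,1)$.

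\begin{prop}
Let $\g$ be $\mathfrak{so}(2k,1)$ with $k\geq2$, $\mathfrak{sp}(k,1)$, or $\mathfrak f_{4(-20)}$. There is a Poisson structure near $0\in\g^*$ which has the same Taylor series as $\pi$ and is not smoothly linearizable.
\end{prop}
\begin{proof}
Put $r=\dim\ft$. We first consider an orbit $G/G_y$ which is not of maximal dimension. The periods of its symplectic form over two-spheres are values of $y\in\g^*$ on the integral lattice of a maximal compact torus of $G_y$. If this torus has dimension $r$, then up to conjugation $y$ lies in $\ft$, and it vanishes on a coroot because it is not regular. In either case the periods span a $\mathbb Q$-vector space of dimension less than $r$.

Now take $\fl$ as in \eqref{wall}. Call a hyperplane of $\ft$ rational if it annihilates a nonzero vector of the integral lattice. Choose $t\in\fz=\ker\beta$ lying on no rational hyperplane other than $\fz$, and choose $b\in\ft\setminus\fz$. Let $B$ be the closed $K$-invariant two-form on $K/K_L$ whose periods are given by $b$. For each $i\geq1$, the point $t/i+sb$ lies on no rational hyperplane for all but countably many $s\in\R$. So we can choose a real function $f\in\mathcal F_\fl$ such that no point $t/i+f(t/i)b$ lies on a rational hyperplane. We take $f$ supported in a narrow cone around $t$, disjoint from its $W$-translates away from $0$.

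Over this cone, the coordinates $\Theta$ project the tube onto $K/K_L$. Pull back $B$ and multiply it by $f\chi$. By Lemma~\ref{estimates} and the bound on $(d\Theta)^{-1}$ in its proof, the result extends by zero to a smooth two-form on $\g$ which is flat at $0$. It is closed on each orbit, since $f\chi$ is constant on orbits. Adding it to the symplectic forms of the orbits defines a Poisson structure $\pi'$ near $0$. This structure has the same leaves and the same Taylor series as $\pi$.

For large $i$, the leaf of $\pi'$ through $t/i$ contains $K\cdot(t/i)\cong K/K_L$, and it is not of maximal dimension. On $K/K_L$ its symplectic form has periods given by $t/i+f(t/i)b$. Since $\fk$ is semisimple, $\pi_2(K/K_L)$ has rank $r$, so these periods span a $\mathbb Q$-vector space of dimension $r$. A linearization would map $K\cdot(t/i)$, for large $i$, into an orbit of the same non-maximal dimension, and would preserve the periods. This contradicts the first paragraph.
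\end{proof}

For $\mathfrak{so}(2k+1,1)$ with $k\geq2$, Corollary~\ref{htwo} removes the infinitesimal obstruction to linearization. The nonlinear statement would require tame estimates for the homotopy operators, which we have not proved.

\end{document}
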